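\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\bH}{\mathbb H}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\sF}{\mathsf F}\newcommand{\sG}{\mathsf G}\newcommand{\bfH}{\mathbf H}
\newcommand{\one}{\mathbf 1}\newcommand{\db}{\bar\partial}\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
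\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\title[Absolute continuity implies quantum mixing]{Absolutely continuous spectrum implies quantum mixing\\ on large hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_n$ be closed hyperbolic surfaces with a uniform spectral gap and a uniform lower bound on the injectivity radius, converging to $\bH$ in the Benjamini--Schramm sense. Let $V_n$ be uniformly bounded potentials, of any size and density. We prove quantum ergodicity and quantum mixing for $-\Delta_{X_n}+V_n$ in every window where the limiting operator on $\bH$ has purely absolutely continuous spectrum. In every other window, eigenfunctions concentrate on sets of small relative volume. For periodic potentials the spectral hypothesis is always satisfied. In particular, quantum ergodicity holds at all energies on locally converging expanding covers of any closed surface of genus at least two, with any metric and any bounded potential. The proof rules out conserved quantities by means of a global Carleman estimate on $\bH$, whose weight comes from a holomorphic one-form on a square-tiled surface.
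\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

In the large-volume version of quantum ergodicity, the energy stays in a fixed window while the space grows. The first theorem of this type is due to Anantharaman and Le Masson \cite{AL}, for regular graphs. Le Masson and Sahlsten \cite{LS} proved its counterpart for hyperbolic surfaces. Their result has been extended to more general observables and to other locally symmetric spaces \cite{ABL,ASa,BMMP}. Hippi \cite{Hippi} strengthened it to quantum mixing in the sense of Zelditch \cite{Zel}.

On graphs a potential can be added. Anantharaman and Sabri \cite{AS} showed that on tree-like expanders, a quantitative form of absolutely continuous spectrum for the local limit implies quantum ergodicity. On surfaces, the only result with a potential that we know of is the theorem of Hippi, Lequen, Mikkelsen, Sahlsten and Uebersch\"ar \cite{HLMSU}. It assumes $\|V_n\|_{L^2}^2=o(\Vol(X_n))$, so that the potential is invisible from a typical point. Those authors ask how far this condition can be relaxed. They also point out that the graph arguments depend on recursions for Green functions, which have no analogue on $\bH$, and that absolute continuity is open even for weak periodic potentials.

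We remove the smallness condition altogether. It is replaced by absolute continuity of the limiting spectrum, with no quantitative strengthening.

\subsection{The main result}

Let $X_n=\Gamma_n\backslash\bH$ be closed connected hyperbolic surfaces. We make three geometric assumptions.
\begin{enumerate}
\item[\textbf{(BSC)}] For each $R$, the points of $X_n$ with injectivity radius at most $R$ have volume $o(\Vol(X_n))$.
\item[\textbf{(UND)}] The injectivity radii of the $X_n$ are bounded away from zero.
\item[\textbf{(EXP)}] The first non-zero eigenvalues of $-\Delta_{X_n}$ are bounded away from zero.
\end{enumerate}
Let $V_n$ be real potentials with $\sup_n\|V_n\|_\infty<\infty$. Lifting $V_n$ to $\bH$ from a uniformly random unit tangent vector gives a random element of a ball in $L^\infty(\bH)$. This ball is compact in the weak-$*$ topology, so the following assumption always holds along a subsequence.
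\begin{enumerate}
\item[\textbf{(LIM)}] The laws of the lifted potentials converge to a probability measure $\PP$.
\end{enumerate}
Fix a compact interval $I\subset\R$. The spectral assumption is:
\begin{enumerate}
\item[\textbf{(AC)}] For $\PP$-almost every $V$, the operator $-\Delta_\bH+V$ has no singular spectrum in $I$.
\end{enumerate}

Let $(\psi_j)$ be any orthonormal eigenbasis of $H_n=-\Delta_{X_n}+V_n$, with eigenvalues $\lambda_j$. We omit the index $n$. Since the potential modulates the density of the eigenfunctions, the reference measure cannot be the volume. As in \cite{AS}, we use the local density of states, and put
\[
\langle a\rangle_{\lambda,\delta}=\frac{\Tr\big(a\,\one_{[\lambda-\delta,\lambda+\delta]}(H_n)\big)}{\Tr\,\one_{[\lambda-\delta,\lambda+\delta]}(H_n)}.
\]

\begin{theorem}\label{thm:main}
Assume {\normalfont\textbf{(BSC)}, \textbf{(UND)}, \textbf{(EXP)}, \textbf{(LIM)}} and {\normalfont\textbf{(AC)}}. Every uniformly bounded sequence of measurable functions $a_n$ on $X_n$ has the following three properties.
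\begin{enumerate}
\item[(1)] $\displaystyle\lim_{\delta\to0}\limsup_{n\to\infty}\frac1{\Vol(X_n)}\sum_{\lambda_j\in I}\big|\langle a_n\psi_j,\psi_j\rangle-\langle a_n\rangle_{\lambda_j,\delta}\big|^2=0$.
\item[(2)] $\displaystyle\lim_{\delta\to0}\limsup_{n\to\infty}\frac1{\Vol(X_n)}\sum_{\substack{j\ne k:\ \lambda_j,\lambda_k\in I\\|\lambda_j-\lambda_k|\le\delta}}|\langle a_n\psi_j,\psi_k\rangle|^2=0$.
\item[(3)] $\displaystyle\lim_{\delta\to0}\limsup_{n\to\infty}\ \sup_{\tau\in\R}\frac1{\Vol(X_n)}\sum_{\substack{j\ne k:\ \lambda_j,\lambda_k\in I\\|\lambda_j-\lambda_k-\tau|\le\delta}}|\langle a_n\psi_j,\psi_k\rangle|^2=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
If the limiting density of states gives $I$ positive mass, then $\Vol(X_n)$ is comparable to the number of eigenvalues in $I$. In (3), frequencies are differences of eigenvalues. The parameter $\sqrt{\lambda-1/4}$ used in \cite{HLMSU} has no special meaning for a large potential.
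\end{remark}

Condition \textbf{(AC)} is exactly what prevents concentration on small sets. For an interval $J$ and $\epsilon>0$, put
\[
c_n(J,\epsilon)=\sup\Big\{\frac1{\Vol(X_n)}\sum_{\lambda_j\in J}\int_A|\psi_j|^2\ :\ A\subset X_n,\ \Vol(A)\le\epsilon\Vol(X_n)\Big\}.
\]

\begin{theorem}\label{thm:converse}
Assume {\normalfont\textbf{(BSC)}, \textbf{(UND)}, \textbf{(EXP)}} and {\normalfont\textbf{(LIM)}}. Then {\normalfont\textbf{(AC)}} holds if and only if
\[
\lim_{\epsilon\to0}\ \sup_{\mathcal J}\ \limsup_{n\to\infty}\sum_{J\in\mathcal J}c_n(J,\epsilon)=0,
\]
where $\mathcal J$ runs over the finite partitions of $I$ into intervals.
\end{theorem}

\subsection{Examples and a version in variable curvature}

Under the condition of \cite{HLMSU} the limiting potential is zero. Then \textbf{(AC)} holds in every window, and the reference measure is asymptotically the normalised volume. For periodic potentials we also need no spectral hypothesis, and the metric may be arbitrary.

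\begin{theorem}\label{thm:periodic}
Let $X$ be a closed connected orientable surface of genus at least two with any smooth metric, and let $V\in L^\infty(X)$ be real.
\begin{enumerate}
\item[(a)] The lift of $-\Delta_X+V$ to the universal cover has purely absolutely continuous spectrum.
\item[(b)] Let $X_n\to X$ be connected finite covers satisfying {\normalfont\textbf{(BSC)}} and {\normalfont\textbf{(EXP)}}. The lifts of $-\Delta_X+V$ to $X_n$ have properties (1) and (2) for every compact interval $I$. They have property (3) if $X$ is hyperbolic.
\item[(c)] If, in (b), $a_n$ sums to zero on each fibre of $X_n\to X$, then $\sum_{\lambda_j\in I}|\langle a_n\psi_j,\psi_j\rangle|^2=o(\Vol(X_n))$.
\end{enumerate}
\end{theorem}

The geodesic flow of $X$ need not be ergodic, and $I$ may lie far below $\sup V$.

\subsection{Comparison with graph methods}

The proof in \cite{AS} needs a tree as the limit, together with moment bounds on its Green function. Bordenave, Letrouit and Sabri \cite{BLS} allow Cayley graphs with cycles. To treat all observables they assume strong convergence, rapid decay and resolvent estimates. On general graphs, expansion and absolutely continuous spectrum are not enough for quantum ergodicity, because there may be hidden symmetries \cite{McK}.

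Our task is to show that $\bH$ admits no such symmetries. As in the operator-algebraic approach to quantum ergodicity \cite{Zel}, the time average of an observable is an operator commuting with the limiting Hamiltonian. If it is not a function of the energy, the generalised eigenfunctions split into two families with no current between them. We multiply these families by holomorphic functions. The result is a pair of spaces that remain decoupled for every operator $e^{-k\phi}(H-E)e^{k\phi}$, where $d\phi$ is a periodic holomorphic one-form. Letting $k\to\infty$ leads to a contradiction. For mixing, the same argument shows that two energies can only be linked by a Moutard transformation, and this is then excluded by a local computation.

The use of a large complex quasimomentum goes back to Thomas \cite{Th}. Holomorphic phases with critical points were introduced by Bukhgeim \cite{Bu}, and were used on Riemann surfaces by Guillarmou and Tzou \cite{GT}. Our rigidity statement is analogous to the irreducibility of Euclidean Bloch varieties \cite{KT}, but it involves no periodicity of the potential. For discrete operators, related results on the absence of eigenvalues are in \cite{Bo,Na}.

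\subsection{Further questions}

The proof gives no rate of convergence. We do not verify \textbf{(AC)} for continuum Anderson models; for a hyperbolic lattice, see Becker and Oltman \cite{BO}. We do not prove (3) in variable curvature. The method is two-dimensional.

\subsection{Outline of the paper}

Section~\ref{sec:pre} fixes notation. Section~\ref{sec:carleman} proves the Carleman estimate, and Section~\ref{sec:rigid} deduces the rigidity statements from it. Section~\ref{sec:spectral} determines the conserved quantities of the limiting operator. The three theorems are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

\subsection{The hyperbolic plane}

We use the disc model with origin $o$, and write $r=d(o,\cdot)$ and $\langle r\rangle=1+r$. The area form is $dm=\rho\,dA$, where $\rho=4(1-|z|^2)^{-2}$, and $\Delta=4\rho^{-1}\partial\db$. The spaces $L^p$, $W^{s,p}$, $W^s=W^{s,2}$ and $C^\alpha$ are defined with the hyperbolic metric, for functions and for forms. We have $W^2\subset C^{1/2}$, and $W^1\subset L^p$ for $2\le p<\infty$. Since $-\Delta\ge1/4$,
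\begin{equation}\label{eq:gap}
\|F\|_{W^1}\le C\|\partial F\|_2=C\|\db F\|_2\qquad(F\in W^1).
\end{equation}
Functions take values in $\C$ or $\C^2$. The symbol $\perp$ refers to the \emph{bilinear} pairing $(a,b)=\int a\cdot b\,dm$. A \emph{disc} is always relatively compact in $\bH$. The Cauchy transform is $\cC g(x)=\frac1\pi\int_\bH\frac{g(z)}{x-z}\,dA(z)$, so that $\db\cC g=g$.

Let $\cO$ be the algebra of functions holomorphic near the closed unit disc. It is M\"obius invariant, and polynomials are uniformly dense in it. To a holomorphic form $\theta\,dz$ we attach the operator $D_\theta=4\rho^{-1}\theta\db$. If $\theta\in\cO$, then $|D_\theta b|\le Ce^{-r}|\nabla b|$. We call the form \emph{bounded} if $\rho^{-1/2}|\theta|$ is bounded; then $D_\theta:W^1\to L^2$ is bounded. For $L=-\Delta+U$, with $U$ bounded, real and diagonal, and for holomorphic $f$,
\begin{equation}\label{eq:leibniz}
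L(fb)=fLb-D_{f'}b .
\end{equation}

\subsection{Covariant families}\label{sec:cov}

Let $G=\mathrm{PSL}(2,\R)$ act ergodically on a standard probability space $(\Omega,\PP)$, preserving $\PP$. Functions, operators and subspaces will depend measurably on $\sigma\in\Omega$. Such a family is \emph{covariant} if replacing $\sigma$ by $g\sigma$ translates it by $g$, on an invariant set of full measure. We suppress $\sigma$, and statements are meant almost surely. A \emph{$G$-module} is a covariant family of closed subspaces of $L^2$ or of $W^2$. By ergodicity it is either almost surely zero or almost surely non-zero.

In Section~\ref{sec:carleman} we fix a cocompact lattice $\Lambda<G$. A \emph{$\Lambda$-module} is defined in the same way with $\Lambda$ in place of $G$, and we also allow subspaces of $\ell^2(\Lambda\times\N)$. Each $\Lambda$-module has a von Neumann dimension, which is the expected trace of its projection on a fundamental domain. Only the zero module has dimension zero, and the usual rank inequalities hold.

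A bounded covariant map between $\Lambda$-modules is \emph{Fredholm} if its kernel is finite-dimensional and its range contains a submodule of finite codimension. Its index is the dimension of the kernel minus the codimension of the closure of the range. It is \emph{compact} if it is a norm limit of maps with finite-dimensional range. We use the following theorem of Breuer \cite{Br}, in the form given in \cite[Section~3]{CPRS}: \emph{a compact perturbation of a Fredholm map is Fredholm, with the same index.}

From now on $U$ is covariant and $\|U\|_\infty\le C$. By the heat kernel bound, $\Ran\one_{[-c,c]}(L)$ is finite-dimensional for every $c$. Hence $L:\cB\to\overline{L\cB}$ is Fredholm for every $\Lambda$-module $\cB\subset W^2$. For $\cT\subset L^2$ we write $L^{-1}\cT=\{a\in W^2:La\in\cT\}$.

\begin{lemma}\label{lem:lattice}
Suppose that $\ker L=0$.
\begin{enumerate}
\item[(a)] If $T:\cE\to L^2$ is a bounded map of $\Lambda$-modules, then $\{\xi\in\cE:T\xi\in LW^2\}$ is dense in $\cE$.
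\item[(b)] The maps $\cA\mapsto\overline{L\cA}$ and $\cT\mapsto L^{-1}\cT$ are inverse bijections between the $\Lambda$-modules in $W^2$ and those in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The modules $\Ran\one_{\{|L|>\epsilon\}}$ lie in $LW^2$. They increase as $\epsilon\downarrow0$, and their codimensions tend to zero. The same is then true of their preimages under $T$, which proves (a). Taking $T$ to be an inclusion gives $\overline{L(L^{-1}\cT)}=\cT$.

The same argument for $L:L^2\to W^{-2}$ shows that elements $Lt$ with $t\in L^2$ are dense in the annihilator of $\cA$ in $W^{-2}$. Each such element annihilates $L^{-1}\overline{L\cA}$. Hence $L^{-1}\overline{L\cA}=\cA$.
\end{proof}

\section{A global Carleman estimate}\label{sec:carleman}

Take a double cover of the torus $\C/2\pi(\Z+i\Z)$ branched over $0$ and $\pi$. It has genus two, so it can be written as $\Lambda\backslash\bH$. Let $\phi:\bH\to\C$ be the lifted covering map, and put $\omega=\phi'$. The form $\omega\,dz$ is $\Lambda$-periodic, hence bounded, and its zeros are simple. Let $Z\subset\bH$ be its zero set. For $k\in\N$, the function
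\[
e_k=e^{k(\phi-\bar\phi)}
\]
has modulus one and is $\Lambda$-periodic. The reason for this choice of surface is that $e_k=1$ on $Z$. All stationary points will therefore contribute with the same sign.

\begin{proposition}\label{prop:carleman}
There are $\alpha>0$ and $\epsilon_k\to0$ such that, for all large $k\in\N$ and all $b\in W^2$,
\[
\|b\|_2+\|b\|_{C^\alpha}\le\epsilon_k\|(\Delta+kD_\omega)b\|_2 .
\]
\end{proposition}

\begin{proof}
We may assume that $b$ is scalar and that $t=(\Delta+kD_\omega)b$ has norm one. We identify $(1,0)$-forms with their coefficients, and put $\eta=1/12$.

\emph{Step 1: stationary phase.} We claim that every holomorphic form $h\in L^2$ satisfies
\begin{equation}\label{eq:toeplitz}
\Big|\int e_k|h|^2\,dA\Big|\ge ck^{-1}\|h\|_2^2 .
\end{equation}
Near $p\in Z$ choose a coordinate $\zeta$ with $\phi-\phi(p)=\zeta^2$, periodically in $p$. Let $h_p$ be the value of $h/d\zeta$ at $p$. Near $p$ we have $e_k=\exp(4ik\operatorname{Re}\zeta\operatorname{Im}\zeta)$. Stationary phase, with a periodic partition of unity and Cauchy's estimates for $h$, gives
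\[
\int e_k|h|^2\,dA=\frac\pi{2k}\sum_{p\in Z}|h_p|^2+O(k^{-2})\|h\|_2^2 .
\]
Let $\chi_p$ be a periodic family of cutoffs, with $\chi_p=1$ near $p$. The function $F=(h-\sum_ph_p\chi_p\,d\zeta)/\omega$ lies in $W^1$, and $\|\db F\|_2^2\le C\sum|h_p|^2$. By \eqref{eq:gap}, $\|h\|_2^2\le C\sum|h_p|^2$. This proves \eqref{eq:toeplitz}.

\emph{Step 2: a decomposition.} Let $\delta(x)=\min(1,d(x,Z))+k^{-1/2}$. H\"older's and Sobolev's inequalities near each zero give $\|\psi/\delta\|_2\le Ck^\eta\|\psi\|_{W^1}$ for $\psi\in W^1$. Let $\chi$ be a cutoff equal to $1$ within distance $k^{-1/2}$ of $Z$, supported within twice that distance, with $|\nabla\chi|\le Ck^{1/2}$. For a form $\psi\in W^1$, put $f=(1-\chi)\psi/\omega$ and $g=\chi\psi-k^{-1}\partial f$. Then
\begin{equation}\label{eq:split}
e_k\psi=k^{-1}\partial(e_kf)+e_kg,\qquad|f|\le Ck^{1/2}|\psi|,\qquad\|\delta g\|_2\le Ck^{-1+\eta}\|\psi\|_{W^1}.
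\end{equation}
The last bound holds because $|g|\le Ck^{-1}(\delta^{-2}|\psi|+\delta^{-1}|\nabla\psi|)$. Holomorphic $L^2$ forms $h$ are orthogonal to $\partial W^1$, and $\|h\|_{W^1}\le C\|h\|_2$. Therefore
\begin{equation}\label{eq:osc}
\Big|\int e_k\psi\bar h\,dA\Big|\le C\|\delta g\|_2\|h/\delta\|_2\le Ck^{-1+2\eta}\|\psi\|_{W^1}\|h\|_2 .
\end{equation}

\emph{Step 3: conclusion.} Put $\psi=\partial b+k\omega b$ and $\psi_0=\partial\Delta^{-1}t$. Then $\|\psi_0\|_{W^1}\le C$, and $h=\psi-\psi_0$ is holomorphic. Since $e_k\psi=\partial(e_kb)$ is orthogonal to $h$,
\[
\int e_k|h|^2\,dA=-\int e_k\psi_0\bar h\,dA .
\]
By \eqref{eq:toeplitz} and \eqref{eq:osc}, $\|h\|_2\le Ck^{2\eta}$. Hence $\|\psi\|_{W^1}\le Ck^{2\eta}$.

Apply \eqref{eq:split} to $\psi$. It gives $\partial\big(e_k(b-f/k)\big)=e_kg$, with $\|g\|_2\le Ck^{-1/2+3\eta}$. By \eqref{eq:gap} and Sobolev's inequality,
\[
\|b\|_p\le C_pk^{-1/4}\qquad(2\le p<\infty).
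\]
The elliptic estimate gives $\|b\|_{C^{1/2}}\le C\|b\|_{W^2}\le Ck^2$. Average $b$ over balls of radius $k^{-5}$ and take $p=80$, to get $\|b\|_\infty\le Ck^{-1/8}$. Interpolating with the $C^{1/2}$ bound gives $\|b\|_{C^\alpha}\to0$ for $\alpha=1/100$.
\end{proof}

\section{Rigidity of holomorphic modules}\label{sec:rigid}

\subsection{Stable modules}

We call a $G$-module $\cB\subset W^2$ \emph{stable} if $D_\theta\cB\subset\overline{L\cB}$ for all $\theta\in\cO$. The inclusion then holds for all bounded forms $\theta\,dz$. Indeed, the forms $s\theta(sz)\,dz$ are uniformly bounded and converge pointwise as $s\uparrow1$.

For $a\in W^2$ and $t\in L^2$, put
\[
\sF(a,t)=\cC(\tfrac14\rho\,a\cdot t).
\]
This function lies in $W^1_{\rm loc}$, and in $W^{1,4}_{\rm loc}$ if $t\in L^4_{\rm loc}$.

\begin{lemma}\label{lem:stable}
Let $\cB$ be stable and let $\cT=\overline{L\cB}$. Then $L$ is injective on $\cB$, and the following hold.
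\begin{enumerate}
\item[(i)] If $a\in W^2$ and $a\perp D_\omega\cB$, then $a\perp\cT$.
\item[(ii)] For almost every $x$, we have $\sF(a,t)(x)=0$ whenever $t\in\cT$, $a\in W^2$, $a\perp\cT$ and $a(x)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $D_\omega:\cB\to\cT$ is compact, being the norm limit of $D_\omega\one_{[0,c]}(-\Delta)$ followed by the projection onto $\cT$. So $L_k=L-kD_\omega:\cB\to\cT$ has the same index as $L:\cB\to\cT$, namely $\dim(\cB\cap\ker L)\ge0$. For large $k$ the potential can be absorbed in Proposition~\ref{prop:carleman}. Then $L_k$ is injective with closed range, so its index is at most zero. Thus $\cB\cap\ker L=0$ and $L_k\cB=\cT$.

Consequently, every $t\in\cT$ can be written as
\begin{equation}\label{eq:solve}
t=Lb_k-kD_\omega b_k,\qquad b_k\in\cB,\qquad\|b_k\|_2+\|b_k\|_{C^\alpha}\to0 .
\end{equation}
In (i) this gives $(a,t)=(La,b_k)\to0$.

For (ii), first let $x=p\in Z$, and put $n=a/(z-p)\in L^2$. The form $\omega\,dz/(z-p)$ is holomorphic and bounded. Hence $(n,D_\omega b_k)=(a,D_{\omega/(z-p)}b_k)=0$, and it remains to show that $(n,\Delta b_k)\to0$. Let $\chi$ be a cutoff equal to $1$ near $p$. The function $(1-\chi)n$ lies in $W^2$, so it contributes $O(\|b_k\|_2)$. Put $g=\db(\chi a)\in W^1$. As $a(p)=0$, we have $\db(\chi n)=g/(z-p)$, with no point mass at $p$. Two integrations by parts give
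\[
\int\chi n\cdot\partial\db b_k\,dA=\int\partial\Big(\frac g{z-p}\Big)\cdot\big(b_k-b_k(p)\big)\,dA .
\]
This is $O(\|b_k\|_{C^\alpha})$, because $|z-p|^{\alpha-1}|\nabla g|$ and $|z-p|^{\alpha-2}|g|$ are integrable. The same integrability shows that there is no boundary term at $p$. So (ii) holds almost surely at $p$.

For $\gamma\in G$, the function $z\mapsto(\gamma z-\gamma x)^{-1}$ is a linear combination of $1$ and $(z-x)^{-1}$. Since $(a,t)=0$, the assertion in (ii) is covariant. It therefore holds almost surely at each given $x$, and Fubini's theorem completes the proof.
\end{proof}

\begin{corollary}\label{cor:noatom}
Almost surely, $\ker L=0$.
\end{corollary}

\begin{proof}
By \eqref{eq:leibniz}, the closed span of $\cO\cdot\ker L$ in $W^2$ is stable.
\end{proof}

So Lemma~\ref{lem:lattice} always applies.

\subsection{Duality}

We call a $G$-module $\cS\subset L^2$ \emph{holomorphic} if $\cO\cS\subset\cS$. Its \emph{dual} is the holomorphic module
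\[
\cS^\natural=(\cO\cdot L^{-1}\cS)^\perp .
\]

\begin{lemma}\label{lem:dual}
Let $\cS$ and $\cS'$ be holomorphic modules.
\begin{enumerate}
\item[(a)] We have $\cS'\subset\cS^\natural$ if and only if $\cS'\perp L^{-1}\cS$, and this relation is symmetric. Hence duality reverses inclusions, $\cS\subset\cS^{\natural\natural}$ and $\cS^{\natural\natural\natural}=\cS^\natural$.
\item[(b)] The module $\cA=L^{-1}\cS^\natural$ is stable, $\cO\cA\subset\cA$, and $\cS^{\natural\natural}=\cA^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lattice}, the relation in (a) says that $(La,b)=0$ for all $a\in L^{-1}\cS'$ and $b\in L^{-1}\cS$. This is symmetric.

For (b), let $a\in\cA$, $b\in L^{-1}\cS$ and $f\in\cO$. By \eqref{eq:leibniz} and (a),
\[
(D_{f'}a,b)=(La,fb)-(a,fLb)=0 .
\]
Since $gD_\theta=D_{g\theta}$, it follows that $D_\theta\cA\subset\cS^\natural=\overline{L\cA}$ for $\theta\in\cO$. Then \eqref{eq:leibniz} gives $\cO\cA\subset\cA$, and the last assertion follows.
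\end{proof}

\subsection{The scalar case}

\begin{theorem}\label{thm:scalar}
Let $U$ be scalar, with $U\ne0$ almost everywhere. If $\cS$ is a non-zero holomorphic module, then $\cS^\natural=0$.
\end{theorem}

\begin{proof}
Suppose not, and put $\cA=L^{-1}\cS^\natural$ and $\cB=L^{-1}\cS^{\natural\natural}$. These modules are non-zero and stable, and
\[
\overline{L\cA}=\cB^\perp,\qquad\overline{L\cB}=\cA^\perp .
\]
Let $O_\cA$ be the open set of points at which some element of $\cA$ is non-zero. Define $O_\cB$ in the same way.

\emph{The two sets meet.} Otherwise $\cA^\perp+\cB^\perp=L^2$. By Lemma~\ref{lem:lattice}, $\cA+\cB$ is then dense in $W^2$, so $O_\cA\cup O_\cB=\bH$. This contradicts the connectedness of $\bH$. Hence there are a disc $D$ and elements $a_0\in\cA$, $b_0\in\cB$ without zeros in $D$.

\emph{Both modules have rank one on $D$.} Let $a\in\cA$ and $t\in\overline{L\cB}$. By Lemma~\ref{lem:stable}(ii), $\sF(a,t)=(a/a_0)\sF(a_0,t)$ on $D$. Applying $\db$ gives
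\[
\db(a/a_0)\,\sF(a_0,t)=0 .
\]
The gradient of a Sobolev function vanishes almost everywhere on its zero set, and $\db\sF(a_0,t)=\frac14\rho a_0t$. So $\sF(a_0,t)\ne0$ almost everywhere on $D\cap\{t\ne0\}$. Take $t=Lb_0$ and $t=D_1b_0$. At almost every point where both vanish we have $Ub_0=0$, so such points form a null subset of $D$. Hence $a/a_0$ is holomorphic on $D$ for every $a\in\cA$. By symmetry, so is $b/b_0$ for every $b\in\cB$.

\emph{Contradiction.} If $D_\omega\cB$ vanished on $D$, Lemma~\ref{lem:stable}(i) would give $C_c^\infty(D)\subset\cA$, which is false. So, by Lemma~\ref{lem:lattice}(a), there are $b,b'\in\cB$ with $Lb'=D_\omega b$, and $D_\omega b\not\equiv0$ on $D$. As $Lb'\in W^1$, we have $b'\in W^{2,4}_{\rm loc}\subset C^1$. Shrink $D$ so that $b'$ and $\db b'$ have no zeros there.

On $D$, every element of $\cB$ is a holomorphic multiple of $b'$. In particular, $Lb'=D_\omega b$ is a holomorphic multiple of $D_1b'$. By \eqref{eq:leibniz}, so is every element of $\overline{L\cB}$. But $\overline{L\cB}=\cA^\perp$ contains the compactly supported function $(\rho a_0)^{-1}\db\varphi$ for every $\varphi\in C_c^\infty(D)$. This is a contradiction.
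\end{proof}

\subsection{Two energies}

This subsection is used only for property (3).

\begin{theorem}\label{thm:vector}
Let $U=\diag(V-E_1,V-E_2)$, where $E_1\ne E_2$ and $V\notin\{E_1,E_2\}$ almost everywhere. Suppose that a non-zero holomorphic module satisfies $\cS\subset\cS^\natural$. Then, almost surely, there are a disc and functions $\beta,\gamma\in W^{1,4}$ on it such that
\begin{equation}\label{eq:moutard}
\partial\beta=\db\gamma=\frac{E_2-E_1}{2(1-|z|^2)^2},\qquad\beta\gamma=\frac{V-(E_1+E_2)/2}{(1-|z|^2)^2}.
\end{equation}
\end{theorem}

\begin{proof}
Put $\cT=\cS^{\natural\natural}$ and $\cA=L^{-1}\cT$. By Lemma~\ref{lem:dual}, $\cA$ is stable and $\cA\perp\cT$. Let
\[
\cA^\circ=\cA\cap W^{2,4}_{\rm loc},\qquad\cA'=L^{-1}(D_\omega\cA)\subset\cA^\circ .
\]
The space $\cA'$ is dense in $\cA$ for the $L^2$ norm. Indeed, suppose that $Ln\perp\cA'$. Then $n\perp D_\omega\cA$ by Lemma~\ref{lem:lattice}(a), so $n\perp\cT$ by Lemma~\ref{lem:stable}(i), and hence $Ln\perp\cA$. Such elements $Ln$ are dense in $(\cA')^\perp$.

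\emph{Step 1.} We claim:
\begin{itemize}
\item[$(*)$] There is no disc on which $\cA^\circ$ consists of holomorphic combinations of two fixed functions in $W^{2,4}$.
\end{itemize}
Choose a coordinate projection $\pi$ with $\pi\cA\ne0$. For the corresponding scalar operator, the dual of the holomorphic module $\overline{\pi\cT}$ is $(\pi\cA)^\perp$, by Lemma~\ref{lem:lattice}(b). By Theorem~\ref{thm:scalar}, $\pi\cA$ is dense in $L^2$, and so is $\pi\cA^\circ$.

If $(*)$ failed, then on some disc all elements of $\pi\cA^\circ$ would have the form $g_0(f_1+f_2g)$. Here $f_1,f_2$ are holomorphic, and $g_0,g\in W^{2,4}$ are fixed. After shrinking the disc we may assume that $g_0$ and $\db g$ have no zeros; if $g$ is holomorphic, we replace it by $\bar z$. All these functions are annihilated by $(\rho g_0)^{-1}\db(\db\varphi/\db g)$, for any test function $\varphi$ on the disc. This contradiction proves $(*)$.

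In particular, suppose that the values of $\cA^\circ$ span $\C^2$ on a disc. Then its elements cannot all satisfy one system $\db a=\Gamma a$ there, since their coordinates in a frame taken from $\cA^\circ$ would be holomorphic.

\emph{Step 2.} Write $a_\pm=(a_1\pm ia_2)/\sqrt2$, so that $a\cdot b=a_+b_-+a_-b_+$. Let $P=-\frac14\rho L$. Then
\[
(Pa)_\pm=\partial\db a_\pm-qa_\pm-\delta a_\mp,
\]
where $\delta$ and $q$ are the first and second right-hand sides in \eqref{eq:moutard}. For $a,b\in\cA^\circ$, put $\sG(b,a)=\sF(b,D_1a)=\cC(b\cdot\db a)$. We have
\begin{equation}\label{eq:green}
\sG(b,a)+\sG(a,b)=a\cdot b,\qquad\cC(b\cdot Pa)-\cC(a\cdot Pb)=\partial\sG(b,a)-a\cdot\partial b .
\end{equation}
These identities are clear for test functions, and they extend to $W^2$ by continuity. By Lemma~\ref{lem:stable}(ii) and the first identity, $\sG(b,a)(x)$ depends only on $b(x)$ and $a(x)$, for almost every $x$.

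Suppose that the values of $\cA^\circ$ span $\C^2$ at no point. On a disc where some $e\in\cA^\circ$ has no zero, write each $a\in\cA^\circ$ as $\alpha e$. Then $\sG(e,a)=\sG(a,e)$, and applying $\db$ gives $(e\cdot e)\db\alpha=0$. By $(*)$, $e\cdot e$ vanishes identically. So on a smaller disc we have, say, $a_-=0$ for all $a\in\cA^\circ$, and hence for all $a\in\cA$. For $a\in\cA'$ this gives $(Pa)_-=0$, so $\delta a_+=0$. Thus $\cA'$ and $\cA$ vanish on that disc, contrary to $(*)$.

\emph{Step 3.} We may therefore work on a disc where two elements of $\cA^\circ$ form a frame. There
\[
\sG(b,a)=\eta\,b_-a_++(1-\eta)\,b_+a_-,
\]
with $\eta\in W^{1,4}$ independent of $a$ and $b$. Apply $\db$, and let $b$ run through the frame. This expresses $(1-\eta)\db a_+$ and $\eta\,\db a_-$ linearly in terms of $a$. By Step 1, $\eta$ takes only the values $0$ and $1$, so it is constant. Exchanging $+$ and $-$ if necessary, we may assume that $\eta=1$. Then $a_+\db b_-=b_+\db a_-$, so
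\[
\db a_-=\beta a_+\qquad(a\in\cA^\circ)
\]
for a fixed $\beta\in W^{1,4}$.

By Lemma~\ref{lem:stable}(ii), $\cC(b\cdot Pa)=b_-c_a+b_+c'_a$, with $c_a,c'_a\in W^{1,4}$ independent of $b$. Applying $\db$ expresses $c'_a\db b_+$ linearly in terms of $b$. So $c_a'=0$ by Step 1, and comparing coefficients gives
\[
(Pa)_-=\beta c_a,\qquad(Pa)_+=\db c_a .
\]
The second identity in \eqref{eq:green} now reads $b_-(c_a-\partial a_+)=a_-(c_b-\partial b_+)$. Hence $c_a=\partial a_+-\gamma a_-$ for a fixed $\gamma\in W^{1,4}$. Substituting, we get
\[
(\partial\beta-\delta)a_++(\beta\gamma-q)a_-=0,\qquad(\beta\gamma-q)a_++(\db\gamma-\delta)a_-=0 .
\]
Since these hold for a frame, \eqref{eq:moutard} follows.
\end{proof}

\begin{lemma}\label{lem:countable}
Fix $V$, a disc and $\tau\ne0$. The system \eqref{eq:moutard} with $E_2=E_1+\tau$ is solvable on this disc for at most one $E_1$.
\end{lemma}

\begin{proof}
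Put $w=\bar z$ and $\kappa=\tau/2$. Every solution has the form
\[
\beta=\frac{\kappa z}{1-zw}+g(w),\qquad\gamma=\frac{\kappa w}{1-zw}+f(z),
\]
with $f$ and $g$ holomorphic. Let $\tilde\beta,\tilde\gamma$ be a solution for a different energy. Subtracting the equations for $\beta\gamma$ and $\tilde\beta\tilde\gamma$ gives
\begin{equation}\label{eq:pole}
\beta f-\tilde\beta\tilde f+\frac{\kappa w}{1-zw}(g-\tilde g)=\frac c{(1-zw)^2},\qquad c\ne0 .
\end{equation}
By analyticity, this holds with $z$ and $w$ independent.

If $g\equiv\tilde g$, then $f-\tilde f$ is a rational function with a pole at $1/w$ for infinitely many $w$, which is impossible. Otherwise, take $w\ne0$ with $g(w)\ne\tilde g(w)$. The rational function $\beta/\tilde\beta$ of $z$ takes the value $1$ exactly at $z=1/w$. Two such values of $w$ therefore give independent linear equations for $f$ and $\tilde f$, with rational coefficients. So $f$ and $\tilde f$ are rational. For generic $w$, the left side of \eqref{eq:pole} then has at most a simple pole at $z=1/w$, while the right side has a double pole.
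\end{proof}

\section{Spectral theory of the limiting operator}\label{sec:spectral}

To include variable curvature, we allow a conformal factor. Let $\mu$ and $V$ be real, covariant and uniformly bounded, with $\mu\ge c>0$. Let
\[
H=-\mu^{-1}\Delta+V\qquad\text{on }L^2(\mu\,dm).
\]
The Hermitian product $\langle\cdot,\cdot\rangle$ and integral kernels are taken with respect to $\mu\,dm$. We write $A\delta_y$ for $A(\cdot,y)$. Operators of the form $\one_J(H)A\one_J(H)$, with $J$ and $A$ bounded, have bounded continuous kernels. Covariant operators carry the trace
\[
\tr A=\EE\fint_{B}A(x,x)\,\mu\,dm,
\]
where $B$ is any ball. We write $\|A\|_{\tr}^2=\tr A^*A$; this is comparable to $\EE\|A\delta_y\|_2^2$. The density of states is $N(J)=\tr\one_J(H)$. It has no atoms, by Corollary~\ref{cor:noatom} with $U=\mu(V-E)$.

\begin{theorem}\label{thm:commutant}
Suppose that, almost surely, the spectral measures of $H$ restricted to $I$ are absolutely continuous with respect to $N$. Let $K=\one_I(H)K\one_I(H)$ be bounded and covariant.
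\begin{enumerate}
\item[(a)] The measure $N$ is absolutely continuous on $I$.
\item[(b)] If $K$ commutes with $H$, then $K=f(H)$ for a non-random function $f$.
\item[(c)] If $\mu=1$ and $HK=K(H+\tau)$ with $\tau\ne0$, then $K=0$.
\end{enumerate}
\end{theorem}

The hypothesis holds under \textbf{(AC)}. Indeed, for almost every $E$, the set of $\sigma$ for which the absolutely continuous part of $H$ has non-zero density at $E$ is null whenever the absolutely continuous part of $N$ has zero density at $E$. By (a), the hypothesis is in fact equivalent to \textbf{(AC)}.

\subsection{Generalised eigenfunctions}

Let $\bfH$ be either $H$ or $\diag(H,H-\tau)$, and let $\nu$ be its density of states. For $E\in\R$, put $L=\mu(\bfH-E)=-\Delta+U$. We call a covariant projection $P$ \emph{admissible} if it commutes with $\bfH$, is supported on a bounded set of energies, and all vectors in its range have spectral measure absolutely continuous with respect to $\nu$.

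Let $J=J_\ell(E)$ be the dyadic interval of length $2^{-\ell}$ containing $E$, and put $p=P\one_J(\bfH)$. Equip $\Ran p$ with the norm
\[
\|u\|_\ell=\nu(J)^{1/2}\langle u,u\rangle^{1/2}.
\]
Its reproducing kernel is $\Pi_\ell=p(\cdot,\cdot)/\nu(J)$. By differentiation of measures, the following quantities have finite limits for $\PP\otimes\nu$-almost every $(\sigma,E)$:
\begin{itemize}
\item the ratio $|J|/\nu(J)$;
\item the integral $\int e^{-3r/2}\Tr\Pi_\ell(x,x)\,dm$;
\item the values $\Pi_\ell(x,y)$, for $x,y$ in a countable dense set.
\end{itemize}
We have $\|(\bfH-E)u\|_\ell\le|J|\,\|u\|_\ell$. So elliptic estimates show that sequences with $\|u_\ell\|_\ell\le1$ are precompact in $C^1_{\rm loc}$, and that
\begin{equation}\label{eq:decay}
\|e^{r/4}D_\theta u\|_2\le C(\sigma,E)\sup|\theta|\,\|u\|_\ell\qquad(\theta\in\cO,\ u\in\Ran p).
\end{equation}
Thus $\Pi_\ell$ converges locally uniformly to a positive definite kernel $\Pi_E$. It is covariant, and $P(x,y)=\int\Pi_E(x,y)\,d\nu(E)$.

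Let $\cH=\cH(\sigma,E)$ be the Hilbert space with reproducing kernel $\Pi_E$. Its elements solve $Lu=0$ and satisfy the analogue of \eqref{eq:decay}. Any local limit of a sequence with $\|u_\ell\|_\ell\le1$ lies in the unit ball of $\cH$, because positivity of $\Pi_\ell-u_\ell\otimes\bar u_\ell$ passes to the limit. By a \emph{column} we mean a function $\Pi_E(\cdot,y)e$, with $y$ in our countable set and $e$ a coordinate vector. The columns span a dense subspace of $\cH$, and each is the limit of the corresponding columns of $\Pi_\ell$.

\subsection{Decoupled families carry no current}

\begin{lemma}\label{lem:HS}
Let $A$ be covariant and let $f$ be a polynomial. Then
\[
\EE\big\|\langle r\rangle^{-1}[f,A]\big\|_{\HS}^2\le C_f\|A\|_{\tr}^2 .
\]
If $\|A\|_{\tr}<\infty$ and the kernel of $A$ has finite range, then $[f,A]$ is almost surely Hilbert--Schmidt.
\end{lemma}

\begin{proof}
We have $|f(x)-f(y)|\le C_f|x-y|$, and $\EE|A(x,y)|^2$ depends only on $d(x,y)$. By the mean value property, the average of $|x-y|^2$ over a hyperbolic circle centred at $x$ is at most $1-|x|^2$. Since $\int\langle r\rangle^{-2}(1-|x|^2)\,dm<\infty$, the first assertion follows. For the second, use $|x-y|\le C(1-|x|)$ at bounded hyperbolic distance, and $\int(1-|x|)^2\,dm<\infty$.
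\end{proof}

Let $P_1,P_2$ be admissible, with associated projections $p_i$ and spaces $\cH_i$. We call them \emph{decoupled} if either $\bar P_2P_1=0$, or $P_1=P_2=\one_Y(\bfH)$ for a Lebesgue null set $Y$. Here the bar denotes complex conjugation.

\begin{lemma}\label{lem:current}
Let $P_1,P_2$ be decoupled. For almost every $(\sigma,E)$, the following holds. For $i\in\{1,2\}$, each column $v\in\cH_i$ and each polynomial $f$, there is $v'\in\cH_i$ such that $w=fv-v'$ satisfies $w/\langle r\rangle\in L^2$. If $i=2$, then moreover
\begin{equation}\label{eq:nocurrent}
(D_\theta u,w)=0\qquad(u\in\cH_1,\ \theta\in\cO).
\end{equation}
\end{lemma}

\begin{proof}
Fix a polynomial $f$ and a column $u_\ell=\nu(J)^{-1}p_1\delta_y$; we omit the coordinate vector. Put
\[
q=\bar p_2,\qquad s_\ell=[\bfH,f]u_\ell=-\mu^{-1}D_{f'}u_\ell,\qquad j_\ell=\nu(J)^{-1}qs_\ell .
\]
Let $c_J$ be the centre of $J$, and let $A=(\bfH-c_J)\one_J(\bfH)/|J|$. Then
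\begin{equation}\label{eq:j}
j_\ell=\frac{|J|}{\nu(J)}\big(Aqfu_\ell-qfAu_\ell\big).
\end{equation}
In particular, $\|j_\ell\|_\ell$ is bounded for almost every $(\sigma,E)$.

\emph{Step 1: $\|j_\ell\|_\ell\to0$ in measure}, on $\Omega$ times a bounded set of energies. Suppose first that $P_1=P_2=\one_Y(\bfH)$. For $\nu$-almost every $E\in Y$ we have $|J|/\nu(J)\to0$, and for $\nu$-almost every $E\notin Y$ we have $\|u_\ell\|_\ell\to0$ almost surely. So the claim follows from \eqref{eq:j}.

Suppose now that $\bar P_2P_1=0$. We first show that $j_\ell(x)\to0$ in measure, for fixed $x$. By \eqref{eq:j}, $j_\ell(x)$ is $|J|/\nu(J)$ times a difference of two terms of the form $\nu(J)^{-1}\langle f\alpha_J,\beta_J\rangle$. Here
\[
\alpha_J=g_J(\bfH)P_1\delta_y,\qquad\beta_J=g_J'(\bfH)\bar P_2\delta_x,\qquad|g_J|,|g_J'|\le\one_J .
\]
So it suffices to show that $\EE\sum_J|\langle f\alpha_J,\beta_J\rangle|\to0$. The sums $\sum_J\|\alpha_J\|^2$ and $\sum_J\|\beta_J\|^2$ are uniformly bounded.

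Write $P_1=K_0+K_1$, where $K_0$ is obtained by restricting the kernel of $P_1$ to $d(x,y)\le R$. Since $P_1\alpha_J=\alpha_J$ and $P_1\beta_J=0$,
\[
\langle f\alpha_J,\beta_J\rangle=\langle[f,K_0]\alpha_J,\beta_J\rangle+\langle fK_1\alpha_J,\beta_J\rangle-\langle f\alpha_J,K_1\beta_J\rangle .
\]
The trace property gives $\EE\sum_J(\|K_1\alpha_J\|^2+\|K_1\beta_J\|^2)\le C\|K_1\|_{\tr}^2$. So the last two terms contribute at most $C\|K_1\|_{\tr}$, which is small for large $R$. For fixed $R$, the operator $[f,K_0]$ is Hilbert--Schmidt by Lemma~\ref{lem:HS}. Also $\max_J\|\alpha_J\|\to0$, because $\nu$ has no atoms. Hence $\sum_J|\langle[f,K_0]\alpha_J,\beta_J\rangle|\to0$ almost surely, and in mean by dominated convergence. Thus $j_\ell(x)\to0$ in measure. By precompactness, $j_\ell\to0$ locally uniformly, in measure.

Next, $qu_\ell=qAu_\ell=0$, so the bracket in \eqref{eq:j} equals $[Aq,f]u_\ell-[q,f]Au_\ell$. As $\tr q\le\nu(J)$, Lemma~\ref{lem:HS} shows that $\|j_\ell/\langle r\rangle\|_2$ is bounded in measure. Finally, $\|j_\ell\|_\ell^2=\langle s_\ell,j_\ell\rangle$, and $e^{r/4}s_\ell$ is bounded in $L^2$ by \eqref{eq:decay}. Splitting the integral at a large radius proves Step 1.

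\emph{Step 2.} Pass to a subsequence along which $\|j_\ell\|_\ell\to0$ almost everywhere, for all columns and all monomials $f$. Along this subsequence,
\begin{equation}\label{eq:small}
\sup\big\{|(D_\theta u_\ell,v)|:v\in\Ran p_2,\ \|v\|_\ell\le1\big\}\to0
\end{equation}
for every polynomial $\theta$. By Lemma~\ref{lem:HS} and Fatou's lemma, for almost every $(\sigma,E)$ there is a further subsequence along which
\[
\nu(J)^{-1/2}\big\|\langle r\rangle^{-1}[z,p_i]\big\|_{\HS},\qquad i=1,2,
\]
is bounded. Comparing kernels, the same holds with any polynomial $f$ in place of $z$.

Let $v_\ell\in\Ran p_i$ be the columns converging to $v$. Put $v_\ell'=p_ifv_\ell$ and
\[
w_\ell=fv_\ell-v_\ell'=[f,p_i]v_\ell .
\]
Then $\|v'_\ell\|_\ell$ and $\|w_\ell/\langle r\rangle\|_2$ are bounded, and a subsequential limit gives $v'$ and $w$. If $i=2$, then
\[
(D_\theta u_\ell,w_\ell)=(D_{f\theta}u_\ell,v_\ell)-(D_\theta u_\ell,v'_\ell)\to0
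\]
by \eqref{eq:small}. By \eqref{eq:decay}, the left side converges to $(D_\theta u,w)$. This proves \eqref{eq:nocurrent} for columns $u$ and polynomials $\theta$. The general case follows by continuity.
\end{proof}

\subsection{From eigenfunctions to holomorphic modules}

For all but countably many $E$, the diagonal entries of $U$ are almost surely non-zero almost everywhere. We discard the exceptional energies, which form a $\nu$-null set.

\begin{proposition}\label{prop:modules}
Let $P_1,P_2$ be decoupled. For $\nu$-almost every $E$ at which $\cH_1$ and $\cH_2$ are non-zero, there are non-zero holomorphic modules with $\cS_2\subset\cS_1^\natural$. If $P_1=P_2$, we can arrange that $\cS_1\subset\cS_2$.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the space of functions $g=zu-u'$ with $u,u'\in\cH_1$ and $g/\langle r\rangle\in L^2$. Define, as closed spans in $L^2$,
\[
\cS_1=\overline{\operatorname{span}}\{D_\theta g:\theta\in\cO,\ g\in\mathcal G\},\qquad\cS_2=\overline{\operatorname{span}}\{D_\theta v:\theta\in\cO,\ v\in\cH_2\}.
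\]
The family $\cO\cdot\mathcal G$ is covariant, because
\[
\frac{az+b}{cz+d}\,u-u'=\frac{z(au-cu')-(du'-bu)}{cz+d}.
\]
So $\cS_1$ and $\cS_2$ are holomorphic modules. Since $D_\theta g=D_{z\theta}u-D_\theta u'$, we have $\cS_1\subset\cS_2$ when $P_1=P_2$.

A solution of $Lu=0$ with $\db u=0$ satisfies $Uu=0$, and so vanishes. Hence $\cS_2\ne0$. If $u\in\cH_1$ is a non-zero column, Lemma~\ref{lem:current} provides $g\in\mathcal G$ with $Lg=-D_1u\ne0$. A non-zero holomorphic function cannot satisfy $g/\langle r\rangle\in L^2$. Hence $\db g\ne0$, and $\cS_1\ne0$.

For $g\in\mathcal G$ we have $Lg\in L^2$. Caccioppoli's inequality gives $\nabla g/\langle r\rangle\in L^2$, and so $e^{3r/4}D_\theta g\in L^2$. Choose measurable sections $s_j$ of the form $D_\theta g$ whose span is dense in $\cS_1$, normalised so that $\|e^{3r/4}s_j\|_2\le2^{-j}$. For $\gamma\in\Lambda$, let $s_{\gamma,j}(\sigma)$ be the translate by $\gamma$ of $s_j(\gamma^{-1}\sigma)$. Put $d_\gamma=d(\cdot,\gamma o)$. The sum $\sum_\gamma(1+d_\gamma)^2e^{-3d_\gamma/2}$ is bounded on $\bH$, so Cauchy--Schwarz gives
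\begin{equation}\label{eq:frame}
\Big\|\sum_{\gamma,j}|\xi_{\gamma,j}|\,|s_{\gamma,j}|\,(1+d_\gamma)\Big\|_2\le C\|\xi\|_{\ell^2}.
\end{equation}
Thus $S\xi=\sum\xi_{\gamma,j}s_{\gamma,j}$ is a bounded map of $\Lambda$-modules, with dense range in $\cS_1$. By Lemma~\ref{lem:lattice}, the functions $a\in W^2$ with $La\in\Ran S$ are dense in $L^{-1}\cS_1$.

Take such an $a$, with $La=S\xi$. Let $w=fv-v'$ be as in Lemma~\ref{lem:current}, with $i=2$. The functions $Lw=-D_{f'}v$ span a dense subspace of $\cS_2$, so it suffices to prove that $(a,Lw)=0$.

Let $\chi_R=\chi(r/R)$, where $\chi$ is smooth, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$. Both $w/\langle r\rangle$ and $\nabla w/\langle r\rangle$ lie in $L^2$, so $[L,\chi_R]w\to0$ in $L^2$. By \eqref{eq:nocurrent}, $(s_{\gamma,j},w)=0$. Therefore
\[
(a,Lw)=\lim_{R\to\infty}(S\xi,\chi_Rw)=\lim_{R\to\infty}\sum_{\gamma,j}\xi_{\gamma,j}\int s_{\gamma,j}\cdot w\,\big(\chi_R-\chi_R(\gamma o)\big)\,dm .
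\]
The last bracket tends to zero pointwise. It is bounded by $Cd_\gamma/\langle r\rangle$ uniformly in $R\ge1$, as one sees by treating $r\le4R$ and $r>4R$ separately. By \eqref{eq:frame} and dominated convergence, the limit is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:commutant}]
Take $\bfH=H$. By Proposition~\ref{prop:modules} and Theorem~\ref{thm:scalar}, any decoupled pair has the following property: for $N$-almost every $E$, one of $\cH_1$ and $\cH_2$ is almost surely zero.

For (a), apply this to $P_1=P_2=\one_Y(H)$, where $Y\subset I$ is Lebesgue null. It gives $\one_Y(H)=0$, so $N(Y)=0$.

For (b), it suffices to treat a projection $K$, since a von Neumann algebra is generated by its projections. Take $P_1=K$ and $\bar P_2=\one_I(H)-K$. Let $Y\subset I$ be the set of energies at which $\cH_1\ne0$. The kernel $\Pi_E$ of $K$ equals that of $\one_I(H)$ for almost every $E\in Y$, and it vanishes for the other energies. Hence $K=\one_Y(H)$.

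For (c), note that $H$ is real and that $K^*K$ commutes with $H$. Taking real and imaginary parts, and then the polar decomposition, we may assume that $K$ is a real partial isometry. Let $\bfH=\diag(H,H-\tau)$, and let $P$ be the projection onto
\[
\{(f,iKf):f\in\Ran K^*K\}.
\]
Then $P$ is admissible and $\bar PP=0$. Suppose that $K\ne0$. Then $\cH\ne0$ on a set of energies of positive $\nu$-measure. For almost all of these, Proposition~\ref{prop:modules} gives a non-zero holomorphic module with $\cS_1\subset\cS_2\subset\cS_1^\natural$. By Theorem~\ref{thm:vector}, \eqref{eq:moutard} with $(E_1,E_2)=(E,E+\tau)$ is almost surely solvable on some disc with rational centre and radius. But for each $V$ this happens for only countably many $E$, by Lemma~\ref{lem:countable}. Since $\nu$ has no atoms, Fubini's theorem gives a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

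\subsection{Passing to the limit}

We allow $H_n=-\mu_n^{-1}\Delta+V_n$ on $L^2(X_n,\mu_n\,dm)$, with $\mu_n$ bounded above and below uniformly. In Theorems~\ref{thm:main} and~\ref{thm:converse}, $\mu_n=1$. We may assume that $a_n$ is real and that $|a_n|\le1$. Write $a_{jk}=\langle a_n\psi_j,\psi_k\rangle$, and define
\[
N_n=\frac{\sum_j\delta_{\lambda_j}}{\Vol(X_n)},\qquad N_n^a=\frac{\sum_ja_{jj}\delta_{\lambda_j}}{\Vol(X_n)},\qquad M_n=\frac{\sum_{j,k}|a_{jk}|^2\delta_{(\lambda_j,\lambda_k)}}{\Vol(X_n)}.
\]
The lifts of $(\mu_n,\mu_nV_n,\mu_na_n)$ lie in a weak-$*$ compact $G$-space $\Omega\subset L^\infty(\bH)^3$. Any subsequence has a further subsequence along which their laws converge. The limit is $G$-invariant and defines covariant functions $\mu,V,a$.

\begin{lemma}\label{lem:limit}
Assume {\normalfont\textbf{(BSC)}, \textbf{(UND)}} and {\normalfont\textbf{(EXP)}}, and consider such a subsequence. Its limit law is ergodic. The measures $N_n$, $N^a_n$ and $M_n$ converge vaguely to $N$, $N^a$ and $M$, where
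\[
N^a(J)=\tr\big(a\one_J(H)\big),\qquad M(J\times J')=\tr\big(a\one_J(H)\,a\one_{J'}(H)\big).
\]
For a bounded interval $J$ and a uniform point $x\in X_n$, the variable $\one_J(H_n)(x,x)$ converges in law to $\one_J(H)(o,o)$.
\end{lemma}

\begin{proof}
A continuous rotation-invariant function $F$ on $\Omega$ induces a function on each $X_n$. Averaging over the base point with the heat kernel gives another such function, $F_t$. By \textbf{(EXP)}, $\operatorname{Var}F_t\le e^{-ct}\operatorname{Var}F$, uniformly in $n$. This inequality passes to the limit, and extends by density to rotation-invariant $L^2$ functions. So $G$-invariant functions are constant.

Choose $c$ so large that $c_1\le U:=\mu(V+c)\le c_2$ on $\Omega$, with $c_1$ large. The kernel of $R=(H+c)^{-1}$ with respect to $\mu\,dm$ is the kernel of
\[
(-\Delta+U)^{-1}=\sum_{i\ge0}\big[(c_2-\Delta)^{-1}(c_2-U)\big]^i(c_2-\Delta)^{-1}.
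\]
This series is dominated term by term by the corresponding expansion of $(c_1-\Delta)^{-1}$. Thus, for $i,i'\ge2$, the quantities $R^i(o,o)$ and $\Tr(\one_BaR^iaR^{i'})$ are uniformly convergent sums. Each term is the integral of a fixed $L^1$ kernel against a tensor product of the functions $\mu$, $\mu V$ and $\mu a$. Such integrals are continuous on $\Omega$. The same holds if either factor $a$ is omitted.

On $X_n$, the corresponding kernels are sums over $\Gamma_n$ of the kernels on $\bH$, and these are $O(e^{-2d(x,y)})$. By \textbf{(UND)} and \textbf{(BSC)}, the non-identity terms have mean $o(1)$ on the diagonal. So all the moments in $R$ converge, and the assertions follow from the Weierstrass theorem. For the last one, we also use that $N$ has no atoms.
\end{proof}

\subsection{Quantum ergodicity and mixing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove (1) and (2) for general $\mu_n$, assuming that the laws of $(\mu_n,\mu_nV_n)$ converge and that \textbf{(AC)} holds for the limit.

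Consider a subsequence as in Lemma~\ref{lem:limit}. Put $A=\one_I(H)a\one_I(H)$ and $\bar a=dN^a/dN$. By the mean ergodic theorem, the averages
\[
\frac1T\int_0^Te^{-it\tau}e^{itH}Ae^{-itH}\,dt
\]
converge in $\|\cdot\|_{\tr}$ to a bounded covariant operator $K_\tau$. It satisfies $HK_\tau=K_\tau(H+\tau)$ and
\[
\|K_\tau\|_{\tr}^2=M\big(\{(E,E')\in I^2:E-E'=\tau\}\big).
\]
By Theorem~\ref{thm:commutant}, $K_\tau=0$ when $\tau\ne0$ and $\mu=1$, while $K_0$ is a function of $H$. Taking traces against functions of $H$ shows that $K_0=(\one_I\bar a)(H)$.

Let $g$ be real and continuous, and let $\delta_n\to0$. Expanding the square and using Lemma~\ref{lem:limit}, we obtain along the subsequence
\begin{equation}\label{eq:variance}
\limsup_n\frac1{\Vol(X_n)}\sum_{\substack{\lambda_j,\lambda_k\in I\\|\lambda_j-\lambda_k|\le\delta_n}}\big|a_{jk}-g(\lambda_j)\one_{j=k}\big|^2\le\int_I|\bar a-g|^2\,dN .
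\end{equation}

Suppose that (2) or (3) fails. Then there is a subsequence, with $\delta_n\to0$ and $\tau_n\to\tau$, along which the normalised sum in (3) stays above a positive constant; for (2) we have $\tau_n=0$. We may assume that Lemma~\ref{lem:limit} applies to it. If $\tau\ne0$, the upper limit of these sums is at most $\|K_\tau\|_{\tr}^2=0$. If $\tau=0$, it is at most the right side of \eqref{eq:variance}, which can be made arbitrarily small by the choice of $g$. Both cases are contradictory.

For (1), fix $\delta$ and choose a subsequence that realises the upper limit and satisfies Lemma~\ref{lem:limit}. Near $I\cap\operatorname{supp}N$, the functions $E\mapsto\langle a_n\rangle_{E,\delta}$ converge uniformly to the continuous function
\[
\bar a_\delta(E)=\frac{N^a([E-\delta,E+\delta])}{N([E-\delta,E+\delta])}.
\]
The remaining eigenvalues in $I$ number $o(\Vol(X_n))$. By \eqref{eq:variance}, the upper limit in (1) is at most $\int_I|\bar a-\bar a_\delta|^2\,dN$.

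Let $\Pi_E$ be the kernel associated with $\one_I(H)$, and put
\[
\Pi_{E,\delta}=\frac{\one_{[E-\delta,E+\delta]}(H)}{N([E-\delta,E+\delta])}.
\]
Since $|a|\le1$,
\[
|\bar a(E)-\bar a_\delta(E)|\le\EE\fint_B\big|\Pi_E(x,x)-\Pi_{E,\delta}(x,x)\big|\,\mu\,dm\le2 .
\]
The middle expression depends only on the law of $(\mu,V)$, and not on the subsequence. For $N$-almost every $E\in I$, the density $\Pi_{E,\delta}(x,x)$ converges almost everywhere to $\Pi_E(x,x)$, and both have mean one. By Scheff\'e's lemma, the middle expression tends to zero as $\delta\to0$. Dominated convergence gives (1).
\end{proof}

\subsection{The concentration criterion}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $\varsigma(J)=\one_J(H)(o,o)$. This is a random measure with mean $N$. By covariance and Theorem~\ref{thm:commutant}(a), \textbf{(AC)} holds if and only if $\varsigma$ is almost surely absolutely continuous with respect to $N$ on $I$.

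Suppose that it is, with density $f$. For $\kappa>0$, Lemma~\ref{lem:limit} gives
\[
\limsup_nc_n(J,\epsilon)\le\epsilon\kappa N(J)+\EE\big(\varsigma(J)-\kappa N(J)\big)_+ .
\]
The sum over any partition is at most $\epsilon\kappa N(I)+\EE\int_I(f-\kappa)_+\,dN$. Let $\epsilon\to0$ and then $\kappa\to\infty$.

Suppose instead that the part of $\varsigma$ on $I$ which is singular with respect to $N$ has expected mass $c>0$. For an interval $J$ with $N(J)>0$, put
\[
A_J=\{x\in X_n:\one_J(H_n)(x,x)>2N(J)/\epsilon\}.
\]
For large $n$, Markov's inequality gives $\Vol(A_J)\le\epsilon\Vol(X_n)$. By Lemma~\ref{lem:limit},
\[
\liminf_n\sum_{J\in\mathcal J}c_n(J,\epsilon)\ge\EE\sum_{J\in\mathcal J}\varsigma(J)\,\one_{\{\varsigma(J)>2N(J)/\epsilon\}}.
\]
Along dyadic partitions, $\varsigma(J)/N(J)\to\infty$ almost everywhere with respect to the singular part. So the lower limit of the right side is at least $c$, for every $\epsilon$.
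\end{proof}

\subsection{Periodic operators}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
By uniformisation, the metric is $\mu$ times a hyperbolic metric, where $\mu$ is smooth and positive on $X=\Gamma\backslash\bH$. The operator is then $-\mu^{-1}\Delta+V$. Take $\Omega=G/\Gamma$, which parametrises the translates of $(\mu,V)$. All the translated operators are unitarily equivalent, so $N(Y)=0$ implies $\one_Y(H)=0$. The hypothesis of Theorem~\ref{thm:commutant} therefore holds on every $I$, and part (a) of that theorem proves (a).

Conditions \textbf{(BSC)} and \textbf{(EXP)} are unaffected by the change of metric, and \textbf{(UND)} is automatic for covers. The law of the lift of $(\mu,\mu V)$ does not depend on $n$. So (b) follows from (a) and the proof of Theorem~\ref{thm:main}.

In (c), the diagonal of the kernel of $R^i$ on $\bH$ is a function lifted from $X$, and so is $\mu$. Their product integrates to zero against $a_n$. Hence $N^a=0$ along every convergent subsequence, and \eqref{eq:variance} with $g=0$ gives (c).
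\end{proof}

\end{document}
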